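# Local list decoding up to capacity, a length-optimal uniform XOR lemma, and uniform hardness amplification in NP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three theorems.

1. Hardness can be amplified uniformly to $1/2-\varepsilon$ with input length $n+O(\log(1/\varepsilon))$ and only $\operatorname{polylog}(1/\varepsilon)$ calls to the original function, for every $\varepsilon$.
2. Approximate local list decoding in polylogarithmic time is possible up to capacity. Hence exact local list decoding at capacity is as local as high-rate unique decoding, up to a polylogarithmic factor.
3. Hardness within NP can be amplified against uniform algorithms to $1/2-N^{-\alpha}$ on inputs of length $N$, for every $\alpha<1/2$.

## 1. Results

Distances are relative Hamming distances, and logarithms are base 2. A *$\delta$-approximate local list decoder* is a randomized algorithm that outputs a list of oracle circuits. For every received word, and every message whose encoding agrees with it sufficiently, with probability at least $3/4$ some circuit must compute a function $\delta$-close to the message.

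Dikstein, Hopkins, Impagliazzo and Pitassi [DHIP] ask how high the rate of such codes can be. In particular, they ask whether $f:\{0,1\}^n\to\{0,1\}$ can be encoded as a function on $n'=n+O(\log(1/\varepsilon))$ bits, with local encoding and efficient decoding from agreement $1/2+\varepsilon$.

For constant $\delta$ and list size $\operatorname{poly}(1/\varepsilon)$, the known results are as follows.

| Source | $n'$ | Encoding time per bit | Decoding time |
|---|---|---|---|
| [IJKW] | $O(n+\log^2\frac1\varepsilon)$ | $\operatorname{poly}(n,\log\frac1\varepsilon)$ | $\operatorname{poly}(n/\varepsilon)$ |
| [DHIP] | $n+O(\log\frac n\varepsilon)$ | $\operatorname{poly}(n/\varepsilon)$ | $\operatorname{poly}(n/\varepsilon)$ |
| [DHIP] | $n+O(\log n+\log^2\frac1\varepsilon)$ | $\operatorname{poly}(n,\log\frac1\varepsilon)$ | $\operatorname{poly}(n/\varepsilon)$ |
| [DHIP] | $n+O(\varepsilon^{-3})$ | $n^{\exp(O(\varepsilon^{-3}))}$ | $n^{\exp(O(\varepsilon^{-3}))}$ |
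| **Theorem 1** | $n+O(\log\frac1\varepsilon)$ | $\operatorname{poly}(n,\log\frac1\varepsilon)$ | $\operatorname{poly}(n/\varepsilon)$ |

Impagliazzo and Wigderson [IW] reach $\varepsilon=2^{-\Omega(n)}$ with $n'=O(n)$ and a polynomial-time encoder, but use exponentially many advice bits. A uniform version was left open in [IJKW] and again in [DHIP].

**Theorem 1 (uniform direct product and XOR lemma).** Let $n\ge2$, let $\varepsilon,\delta\in(0,1/2)$, and put $\Lambda=\log(1/(\varepsilon\delta))$.

**(a)** There is a map $\mathrm{Gen}:\{0,1\}^{n+O(\Lambda)}\to(\{0,1\}^n)^k$ with $k=\operatorname{poly}(\Lambda/\delta)$ and the following property. Any $f$ can be $\delta$-approximately list decoded from any oracle that outputs the tuple $f(\mathrm{Gen}(z))\in\{0,1\}^k$ with probability at least $\varepsilon$ for uniform $z$. The list size is $\varepsilon^{-1}\operatorname{poly}(\Lambda/\delta)$. The oracle may use coins, which the decoder supplies.

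**(b)** There is an encoding $f\mapsto F$ such that $F$ has $n+O(\Lambda)$ input bits and each value of $F$ is an XOR of $\operatorname{poly}(\Lambda/\delta)$ values of $f$. It is $\delta$-approximately list decodable from agreement $1/2+\varepsilon$, with list size $\varepsilon^{-2}\operatorname{poly}(\Lambda/\delta)$.

In both parts, encoding takes time $\operatorname{poly}(n\Lambda/\delta)$ per symbol and decoding takes time $\operatorname{poly}(n/(\varepsilon\delta))$.

Thus $F\in\mathrm P^f$ even for $\varepsilon=2^{-\Omega(n)}$ and $\delta=1/\operatorname{poly}(n)$. For constant $\delta$, the added length is optimal up to a constant factor, since binary capacity at this radius is $\Theta(\varepsilon^2)$.

[DHIP] also ask whether local list decoding of this kind can reach capacity.

**Theorem 2 (capacity).** Fix $R,\gamma,\delta>0$ with $R+\gamma<1$, and an integer $\ell$. For all large $N$ there is an explicit $\mathbb F_2$-linear code on $N$ message bits, of rate at least $R$ and constant alphabet size, with the following properties.

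- Each code symbol can be computed in time $\operatorname{polylog}N$.
- Suppose we are given $\ell$ candidates for each symbol, and the true symbol is among them in at least an $R+\gamma$ fraction of positions. Then the message can be $\delta$-approximately locally list decoded, with constant list size, in time $\operatorname{polylog}N$.

The query complexity is $O(\log^C N)$ for an absolute constant $C$.

**Corollary 3.** There are capacity-achieving *exact* locally list-decodable codes with constant alphabet, constant list size and $\exp(O(\sqrt{\log N\log\log N}))$ queries. For each fixed $\varepsilon$, there are also binary codes with these bounds, rate $\Omega(\varepsilon^3)$ and radius $1/2-\varepsilon$.

The previous bound at capacity was $\exp(O(\log^{3/4}N(\log\log N)^{1/4}))$ queries with growing lists, or $N^{0.01}$ queries with constant lists [KRSW]. [DHIP] obtained our query bound for binary codes of rate $\exp(-O(\varepsilon^{-3}))$. Corollary 3 matches the best query bound for unique decoding [KMRS].

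The amplification theorems of [DHIP] need a class closed under Turing reductions, so they do not apply to NP. Against circuits, O'Donnell [OD] amplified hardness within NP to advantage about $N^{-1/2}$, and [HVV] go further for balanced functions. Against uniform algorithms, the best advantage we know of is Trevisan's $(\log N)^{-\Omega(1)}$ [Tre]; see also [BKS].

**Theorem 4 (uniform amplification in NP).** Fix $0<\alpha<1/2$. Suppose every NP language has a probabilistic polynomial-time algorithm that is correct with probability at least $1/2+N^{-\alpha}$ on uniform inputs of every large length $N$. Then, for every $c$, every NP language has such an algorithm that is correct with probability at least $1-n^{-c}$ on uniform inputs of every large length $n$.

**Methods.** There are three new ingredients.

- A linear program carries advice across a sparse graph. A conservation law keeps noise from accumulating along the way (Section 3).
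- A greedy merging procedure recovers from lists that are exponentially longer than the blocks they describe (Section 4).
- A slice function gives NP an explicit hard core (Section 6).

The idea of carrying advice along explicit routes comes from [DHIP]. Our decoders are not claimed to have low depth, so the parallel results of [DHIP] are not subsumed. Exact constant-rate decoding with polylogarithmically many queries remains open.

## 2. Standard tools

**Fact A (expanders; powers of the graphs in [GG]).** For $\lambda\in(0,1/2)$ there is a power of two $d=\operatorname{poly}(1/\lambda)$ with the following property. For each $n$ there are permutations $\pi_1,\dots,\pi_d$ of $\{0,1\}^n$, computable and invertible in time $\operatorname{poly}(n,\log(1/\lambda))$, such that every $[0,1]$-valued $\phi$ satisfies
$$\mathbb E_x\big(\mathbb E_j\,\phi(\pi_jx)-\mathbb E\phi\big)^2\le\lambda^2 .$$

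**Fact B (samplers [RVW]).** For $\eta,\beta\in(0,1/2)$ there are $r=O(\log(1/(\eta\beta)))$ and $k=\operatorname{poly}(\log(1/\beta)/\eta)$ with the following property. For each $n$ there are maps $S_1,\dots,S_k:\{0,1\}^{n}\times\{0,1\}^r\to\{0,1\}^n$ such that, for every $[0,1]$-valued $\phi$,
$$\Pr_z\big[\,|\mathbb E_i\,\phi(S_i(z))-\mathbb E\phi|>\eta\,\big]\le\beta .$$
Each map $x\mapsto S_i(x,y)$ is a permutation, computable and invertible in time $\operatorname{poly}(n,r)$. The construction is $S_i(x,y)=\pi_{\mathrm{Ext}(y,i)}(x)$, where one can use the extractor of [GUV].

**Fact C (Reed–Solomon concatenated with Hadamard [STV]).** There is a binary linear code on $k$ bits, of power-of-two length $\operatorname{poly}(k/\varepsilon)$, whose distinct codewords have correlation at most $\varepsilon^2/2$ in absolute value. Each code bit is computable in time $\operatorname{poly}(k,\log(1/\varepsilon))$. All codewords with correlation at least $\varepsilon$ with a given word can be found in time $\operatorname{poly}(k/\varepsilon)$.

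**Fact D (global list recovery [KRSW]).** Fix $R,\gamma,\ell$ with $R+\gamma<1$. For all large lengths there are $\mathbb F_2$-linear codes of rate at least $R$ over a fixed alphabet, with polynomial-time encoding and the following property. Given $\ell$ candidates per position, only $O(1)$ codewords match the candidates in at least an $R+\gamma$ fraction of positions, and they can be found in polynomial time. Lengths are adjusted by padding. The decoder can be made deterministic by enumerating the constant-dimensional candidate spaces that it computes.

## 3. Computing best responses locally

### 3.1 The graph

Our graph is generated by elementary matrices, in the spirit of [KO]. Let $q$ be a power of two and let $m\ge5$. Write $\mathbb F=\mathbb F_{q^m}=\mathbb F_q(\theta)$. This field can be constructed in time $\operatorname{poly}(m\log q)$ [Sho].

Let $\Omega=\mathbb F^3\times\mathbb F^3$. For $M\in\mathbb F_q^{3\times3}$ define
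$$A_M(x,y)=(x,\;y+Mx),\qquad B_M(x,y)=(x+\theta My,\;y).$$
Then $A_MA_{M'}=A_{M+M'}$ and $B_MB_{M'}=B_{M+M'}$. Also, $A_M$ commutes with $B_{M'}$ whenever $MM'=M'M=0$.

We make $\Omega$ the edge set of a $D$-regular bipartite multigraph, where $D=q^9$. Its sides $V$ and $P$ are copies of $\mathbb F_q^{6m-9}$. View $x$ and $y$ as $3\times m$ matrices over $\mathbb F_q$.

- If $x$ has rank 3, let $J$ be its set of pivot columns. The edge $(x,y)$ has *port* $M=y_Jx_J^{-1}$. Its left endpoint consists of $x$ and the columns of $y-Mx$ outside $J$.
- Otherwise let $J=\{1,2,3\}$. The port is $y_J$, and the left endpoint consists of $x$ and the other columns of $y$.

This gives an efficiently computable and invertible bijection $\Omega\to V\times[D]$. Define right endpoints in the same way, with $(\theta y,x)$ in place of $(x,y)$. Write $v(e)$ and $p(e)$ for the two endpoints of $e$.

Call $e=(x,y)$ *generic* if both $x$ and $y$ have rank 3. All but a $2q^{3-m}$ fraction of edges are generic. For generic $e$, the edges at $v(e)$ are exactly the $A_Me$, and the edges at $p(e)$ are exactly the $B_Me$.

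Let $\sigma:\Omega\times[L]\times[\ell]\to[0,1]$ be a rational-valued oracle. It scores a left label and a right label on each edge. For a labeling $b:P\to[\ell]$, put
$$\sigma_b(e,a)=\sigma(e,a,b(p(e))),\qquad g_b(v,a)=\mathbb E_{e:\,v(e)=v}\,\sigma_b(e,a),\qquad \operatorname{opt}(b)=\mathbb E_v\max_a g_b(v,a).$$

On a complete bipartite graph, guessing a few values of an unknown $b$ lets every left vertex respond almost optimally [AKK]. The next theorem does the same on our sparse graph.

**Theorem 5 (local best response).** For each $k\ge1$ there is an algorithm that takes coins $\rho$, advice $\beta\in[\ell]^k$ and a vertex $v\in V$, and outputs a label $a_{\rho,\beta}(v)$. It queries $\sigma$ on $O(mq^2)$ edges. Its time is polynomial in $q,m,L,\ell,k$ and the bit length of the scores. For every $b$,
$$\mathbb E_\rho\max_\beta\,\mathbb E_v\,g_b(v,a_{\rho,\beta}(v))\ \ge\ \operatorname{opt}(b)-Y-O\!\left(m\sqrt{(L+\ell)/q}\right),$$
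where $Y=\sqrt{L/k}$. When $k=1$, the bound also holds with
$$Y=\mathbb E_e\max_a|\sigma_b(e,a)-g_b(v(e),a)|.$$

### 3.2 Routing

A *move* of type $(A,i,j)$ with coefficient $s\in\mathbb F_q$ is $A_{sE_{ij}}$, that is, $y_i\mathrel{+}=sx_j$. A move of type $(B,i,j)$ is $B_{sE_{ij}}$, that is, $x_i\mathrel{+}=s\theta y_j$.

**Lemma 6.** There is a fixed sequence of $\tau=O(m)$ types, alternating $A,B,\dots,A,B$, in which consecutive types commute and which has the following property. From any $\xi\in\mathbb F^6$ one can efficiently compute coefficients $s_1,\dots,s_\tau$ whose moves have the combined effect
$$y_1\mathrel{+}=\xi_1x_2,\quad y_2\mathrel{+}=\xi_2x_3,\quad y_3\mathrel{+}=\xi_3x_1,\quad\text{then}\quad x_1\mathrel{+}=\xi_4y_2,\quad x_2\mathrel{+}=\xi_5y_3,\quad x_3\mathrel{+}=\xi_6y_1 .$$

*Proof.* Fix $i\ne j$ and $\zeta\in\mathbb F$. Let $H$ be the move $y_j\mathrel{+}=x_j$ followed by $x_j\mathrel{+}=\theta y_j$. On $(x_j,y_j)$ it has determinant 1 and trace $2+\theta=\theta$. Hence $H+H^{-1}=\theta I$.

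Write $\zeta$ as a polynomial in $\theta$ of degree less than $m$, substitute $H+H^{-1}$, and expand. This gives
$$\zeta I=\sum_{|r|<m}c_rH^r,\qquad c_r\in\mathbb F_q.$$
Apply $H^{-m}$. Then, for $r=-m+1,\dots,m-1$, apply $H$ followed by $y_i\mathrel{+}=c_rx_j$. Finally apply $H^{-(m-1)}$. The net effect is $y_i\mathrel{+}=\zeta x_j$. To get $x_i\mathrel{+}=\zeta y_j$, expand $\zeta/\theta$ and use the moves $x_i\mathrel{+}=c_r\theta y_j$. The types used do not depend on $\zeta$.

Types $(A,i,j)$ and $(B,i',j')$ commute if $i'\ne j$ and $j'\ne i$. Since there are three indices, any two $A$-types commute with a common $B$-type, and vice versa. So we obtain the required pattern by inserting at most two moves with coefficient zero in each gap and at each end. ∎

If all coordinates of $x$ and of $y'$ are nonzero, exactly one $\xi$ takes $(x,y)$ to $(x',y')$. Six divisions find it.

### 3.3 Ladders

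Let $G=(G_1,G_2)\in\mathrm{GL}_3(\mathbb F_q)^2$ act by $(x,y)\mapsto(G_1x,G_2y)$. Let $U_t(s)$ be the conjugate by $G$ of the move with the $t$-th type and coefficient $s$. Then $U_t(s)=A_{sM_t}$ for odd $t$, and $U_t(s)=B_{sM_t}$ for even $t$. Here $M_t$ has the form $G_2E_{ij}G_1^{-1}$ or $G_1E_{ij}G_2^{-1}$. For uniform $G$, each $M_t$ is therefore a uniform rank-one matrix.

A triple $(\omega_0,G,\xi)$ with $\omega_0\in\Omega$ defines a *ladder*. Set $\omega_t=U_t(s_t)\omega_{t-1}$. Layer $t$ is the indexed family
$$\mathcal L_t=(U_t(s)\omega_t)_{s\in\mathbb F_q},\qquad 1\le t\le\tau .$$
It contains both $\omega_{t-1}$ and $\omega_t$. Call its members *nodes*, and treat them as distinct even if they coincide in $\Omega$. A node $z$ stands for the right vertex $p(z)$ if $t$ is odd, and for the left vertex $v(z)$ if $t$ is even.

For nodes $z=U_t(s)\omega_t$ and $z'=U_{t+1}(s')\omega_t$ in consecutive layers, commutativity lets us define
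$$e(z,z')=e(z',z)=U_{t+1}(s')z=U_t(s)z'.$$
If $z$ and $z'$ are generic, this edge joins the two vertices they stand for. Call the ladder *generic* if all its nodes are. In a generic ladder, consecutive layers span complete bipartite graphs.

Now let $(\omega_0,G,\xi)$ be uniform. For fixed $G$ and $\xi$, each node is a bijective function of $\omega_0$. So each node is uniform in $\Omega$ and independent of $G$. Each edge $e(z,z')$ is uniform for the same reason. In particular, the ladder is generic except with probability $2\tau q^{4-m}=O(m/q)$.

The edges from a node $z$ to an adjacent layer $t'$ form the line $(U_{t'}(s)z)_s$. Such lines sample well.

**Lemma 7.** Let $z\in\Omega$ be uniform, and let $M$ be an independent uniform rank-one matrix. For any $\phi_1,\dots,\phi_L:\Omega\to[0,1]$,
$$\mathbb E\max_a\big|\mathbb E_{s\in\mathbb F_q}\phi_a(A_{sM}z)-\mathbb E_{X\in\mathbb F_q^{3\times3}}\phi_a(A_Xz)\big|\le\sqrt{2L/q}.$$
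The same holds with $B$ in place of $A$.

*Proof.* Replacing $z$ by $A_Xz$ for uniform $X$ does not change its distribution. So fix $z$ and $a$, and consider $\psi(X)=\phi_a(A_Xz)$.

Averaging along direction $M$ kills the additive character indexed by a matrix $C$ unless $\sum_{ij}C_{ij}M_{ij}=0$. Write $M=uw^{T}$ with independent uniform nonzero vectors $u,w$. For $C\ne0$ we have $\Pr[u^TCw=0]\le2/q$. By Parseval,
$$\mathbb E_{X,M}\big(\mathbb E_s\psi(X+sM)-\mathbb E\psi\big)^2\le2/q.$$
Sum over $a$ and apply Cauchy–Schwarz. ∎

### 3.4 Proof of Theorem 5

**The algorithm.** The coins $\rho$ specify uniform $\omega_0$ and $G$, a port, elements $s^*,r_1,\dots,r_k\in\mathbb F_q$, and coins for one final sample. Sampling to finite precision costs only $O(1/q)$ in the bound.

On input $v$, let $z^*$ be the edge at $v$ with the chosen port, and put $\omega'=U_\tau(-s^*)z^*$. Find the $\xi$ that takes $G^{-1}\omega_0$ to $G^{-1}\omega'$. If one of the six divisors is zero, output any label. Otherwise build the ladder. It has $\omega_\tau=\omega'$, and $z^*$ is the node of $\mathcal L_\tau$ with index $s^*$. The nodes $z_i=U_1(r_i)\omega_0$ of $\mathcal L_1$ do not depend on $v$.

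For each left node $z'$, introduce a variable probability vector $\mu_{z'}$ on $[L]$. For a right node $z$, an adjacent layer $t$ and a label $c\in[\ell]$, put
$$h_t(z,c)=\mathbb E_{z'\in\mathcal L_t}\sum_a\mu_{z'}(a)\,\sigma(e(z,z'),a,c).$$
Maximize
$$\Psi(\mu)=\frac1k\sum_{i=1}^k h_2(z_i,\beta_i)\;-\sum_{t=3,5,\dots,\tau-1}\mathbb E_{z\in\mathcal L_t}\max_c\big|h_{t-1}(z,c)-h_{t+1}(z,c)\big| .$$
This is a linear program of polynomial size. Solve it deterministically, without reference to $s^*$, and output a sample from $\mu_{z^*}$.

**The distribution of the ladder.** For uniform $v$, the variables $\omega_0,G,\omega',s^*$ are uniform and independent. The map $(\omega_0,G,\omega')\mapsto(\omega_0,G,\xi)$ is defined and injective on all but a $6q^{-m}$ fraction of triples, and the two spaces have equal size. At a cost of $6q^{-m}$, we may therefore assume that the ladder is uniform and that $s^*$ is independent of it.

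Fix $b$ and take the advice $\beta_i=b(p(z_i))$. It depends only on $\rho$ and $b$. For even $t$ put
$$\Phi_t(\mu)=\mathbb E_{z\in\mathcal L_t}\sum_a\mu_z(a)\,g_b(v(z),a).$$
We must bound $\mathbb E\,\Phi_\tau(\mu)$ from below for the optimal $\mu$. All expectations below are restricted to generic ladders.

**Conservation.** For an even layer $t$ and an adjacent layer $t'$, let
$$X_{t,t'}=\mathbb E_{z\in\mathcal L_t}\max_a\big|g_b(v(z),a)-\mathbb E_{z'\in\mathcal L_{t'}}\sigma_b(e(z,z'),a)\big|.$$
Lemma 7 gives $\mathbb E X_{t,t'}\le\sqrt{2L/q}$.

Let $t\ge3$ be odd. Exchanging the order of averaging shows that *every* $\mu$ satisfies
$$\big|\Phi_{t\pm1}(\mu)-\mathbb E_{z\in\mathcal L_t}h_{t\pm1}(z,b(p(z)))\big|\le X_{t\pm1,t}.$$
So $\Phi_{t-1}-\Phi_{t+1}$ is at most $X_{t-1,t}+X_{t+1,t}$ plus the $t$-th penalty term of $\Psi$.

Define $X_0$ like $X_{2,1}$, but averaging only over $z_1,\dots,z_k$. Then $\Phi_2$ is within $X_0$ of the first term of $\Psi$. Telescoping gives, for every $\mu$,
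$$\Phi_\tau(\mu)\ \ge\ \Psi(\mu)-X_0-\sum_{t=3,5,\dots,\tau-1}(X_{t-1,t}+X_{t+1,t}).\tag{1}$$
The $z_i$ are independent uniform nodes of $\mathcal L_1$, so $\mathbb EX_0\le\sqrt{L/k}+\sqrt{2L/q}$. If $k=1$, the edge $e(z_1,z)$ is uniform, so $\mathbb EX_0$ is also at most the second value of $Y$ in the theorem.

**The optimum is large.** Let $a^*(v)$ maximize $g_b(v,\cdot)$, and let $\mu^*_z$ be the point mass at $a^*(v(z))$.

The first term of $\Psi(\mu^*)$ averages $\sigma_b(e,a^*(v(e)))$ over edges that are individually uniform. Its expectation is at least $\operatorname{opt}(b)-O(m/q)$.

For $\mu^*$, both $h_{t-1}(z,c)$ and $h_{t+1}(z,c)$ are averages of the fixed function $e\mapsto\sigma(e,a^*(v(e)),c)$ along $B$-lines through $z$. By Lemma 7, each penalty term has expectation at most $2\sqrt{2\ell/q}$.

The optimal $\mu$ satisfies $\Psi(\mu)\ge\Psi(\mu^*)$. Taking expectations in (1) proves the theorem. ∎

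## 4. Proof of Theorem 1

A *block system* on a set $X$ is a family of tuples of elements of $X$, called blocks. All blocks have the same length, called the *width*. The *blow-up* is the total length of the blocks divided by $|X|$.

An *$\ell$-listing* assigns $\ell$ binary strings to each block. For $f:X\to\{0,1\}$, define:

- $\operatorname{err}(f)$, the average over blocks $S$ of the distance from $f|_S$ to the nearest listed string;
- $\operatorname{miss}(f)$, the fraction of blocks whose list does not contain $f|_S$.

### 4.1 Reducing the message length

**Lemma 8.** For all $n,\ell\ge1$ and $\eta\in(0,1/2)$, there is a block system on $\{0,1\}^n$ with blow-up $\operatorname{poly}(\ell/\eta)$ and power-of-two width $\operatorname{poly}(n\ell/\eta)$. Its entries are computable in time $\operatorname{poly}(n,\log(\ell/\eta))$.

Given oracle access to an $\ell$-listing, a randomized decoder defines $\ell$ functions, each computable in time $\operatorname{poly}(n\ell/\eta)$. For every $f$, the expected distance from $f$ to the nearest of them is at most $8\operatorname{err}(f)+\eta$.

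*Proof.* Let $q$ be the least power of two above $Cn^2\ell/\eta^2$, for a large constant $C$. If $2^n<q^{30}$, use a single block. Otherwise let $m=\lfloor n/(6\log q)\rfloor$, and identify the domain with $V\times[D]\times[w]$, where $w<q^6$.

Apply Fact A on $[D]$ with $\lambda=\eta/(2\sqrt\ell)$. The *piece* of the edge with left endpoint $v$ and port $i$ is the tuple
$$(v,\pi_j(i),u)_{j\in[d],\,u\in[w]}.$$
Each vertex of $V\cup P$ gives one block, the concatenation of the pieces of its edges. The width is $Ddw$ and the blow-up is $2d$.

The block of $v\in V$ contains each point of $X_v=\{v\}\times[D]\times[w]$ exactly $d$ times. Taking majorities turns its $a$-th string into a function $f_{v,a}$ on $X_v$. This at most doubles the distance from $f$.

Let $\sigma(e,a,c)$ be the agreement, on the piece of $e$, between $f_{v(e),a}$ and the $c$-th string of $p(e)$. Run Theorem 5 with $k=1$. For each advice value $\beta\in[\ell]$, output the function that equals $f_{v,a_{\rho,\beta}(v)}$ on each $X_v$.

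For the analysis, let $\epsilon_V$ and $\epsilon_P$ be the average errors of the best listed strings on the two sides. Then $\epsilon_V+\epsilon_P=2\operatorname{err}(f)$. Let $b$ select the best strings on $P$. Let $\zeta(e)$ be the error of the selected string on the piece of $e$, and let $\zeta(v)$ be its average over the edges at $v$.

Let $\Delta(v,a)$ be the distance of $f_{v,a}$ from $f$ on $X_v$, and let $\Delta(e,a)$ be that distance on the piece of $e$. The triangle inequality, followed by averaging over the edges at $v$, gives
$$|1-\sigma_b(e,a)-\Delta(e,a)|\le\zeta(e),\qquad |1-g_b(v,a)-\Delta(v,a)|\le\zeta(v).$$
Hence $\operatorname{opt}(b)\ge1-2\epsilon_V-\epsilon_P$. By Fact A,
$$\mathbb E_e\max_a|\Delta(e,a)-\Delta(v(e),a)|\le\lambda\sqrt\ell,$$
so $Y\le2\epsilon_P+\eta/2$. The last error term in Theorem 5 is at most $\eta/2$, by the choice of $q$. The expected distance is therefore at most
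$$(2\epsilon_V+\epsilon_P)+2\epsilon_P+\epsilon_P+\eta\le8\operatorname{err}(f)+\eta.\qquad∎$$

### 4.2 Reducing the width to polylogarithmic

**Lemma 9.** Let $K=2^{h-1}K_0$, where $h\ge1$ and $K_0$ is a power of two. For $\ell\ge2$ and $\eta\in(0,1/2)$, there is an explicit block system on $[K]$ with $hK\operatorname{poly}(\ell/\eta)$ blocks and width $\operatorname{poly}((\log\ell)/\eta)$.

From any $\ell$-listing one can compute $O(\ell/\eta)$ strings in time $\operatorname{poly}(K,2^{K_0},\ell/\eta)$. Every $f$ is within distance $h(3\eta+2\operatorname{miss}(f))$ of one of them.

*Proof.* Take the binary tree of dyadic intervals of $[K]$, with $h$ levels and leaves of size $K_0$. For each interval $I$, apply Fact B on $I$ with accuracy $\eta$ and failure probability $\beta=1/(64\ell)$. Each seed gives a block. Thus $I$ has $n_I=2^r|I|$ blocks, and all levels have equally many blocks.

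Process the tree from the leaves upward. The candidates at a leaf are all strings on it. The candidates at any other interval are all concatenations of strings retained at its two children.

An *entry* is a block $S$ of $I$ together with a position in its list. For each multiple $\vartheta$ of $\eta$ in $[0,2]$, run the following procedure separately.

> A candidate $g$ *covers* an entry if $g|_S$ is within distance $\vartheta$ of the entry's string. While some candidate covers at least $n_I/8$ entries that are not yet covered, retain it and declare those entries covered.

There are $\ell n_I$ entries, so each run retains at most $8\ell$ candidates. Also retain one arbitrary candidate, so that no list is empty. Output the strings retained at the root.

Fix $f$. Call $I$ *good* if at least half its blocks list the correct string, and mark one correct entry in each such block. Suppose $I$ is good. Let $g$ be its best candidate, at distance $\Delta$ from $f|_I$. Consider the run with $\vartheta\in[\Delta+\eta,\Delta+2\eta)$.

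By sampling, $g$ covers all but at most $\beta n_I$ marked entries. When the run ends, fewer than $n_I/8$ of the entries covered by $g$ are still uncovered. So the candidates retained in this run cover at least $n_I/4$ marked entries.

One of these candidates, $g'$, covers at least $n_I/(32\ell)>\beta n_I$ marked entries. On the block of one of those entries, the sampler is accurate for $g'\oplus f$. Therefore
$$\operatorname{dist}(g',f|_I)\le\vartheta+\eta\le\Delta+3\eta .$$

It follows that each level increases the average best distance by at most $3\eta$ plus the fraction of its intervals that are bad. That fraction is at most twice the miss rate of the level. Summing over the levels proves the lemma. ∎

### 4.3 Proof of part (a)

Put $\eta=c\delta/\Lambda$ for a small absolute constant $c$, and put $\ell=\lceil(4/\varepsilon)\ln(1/\eta)\rceil$. Let $L=O(\ell/\eta)$ be the list bound in Lemma 9, and let $Q=L/\eta$. Then $\log Q=O(\Lambda+\log(1/c))$.

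**Construction.** Apply Lemma 8 three times with parameters $(L,\eta)$: first to $\{0,1\}^n$, then to the positions of each resulting block, and then once more. The successive widths are at most
$$(Qn)^{O(1)},\qquad (Q\log n)^{O(1)},\qquad \big(Q(1+\log\log n)\big)^{O(1)}\le Q^{O(1)}\log n .$$

Apply Lemma 9 to the positions of each third-stage block. We can take $h=O(\log Q)$ and $K_0\le\log n$. The result has $2^nQ^{O(1)}$ blocks, each of width $\operatorname{poly}(\Lambda/\delta)$. Add dummy blocks to make their number a power of two, at most doubling it.

Apply Fact B to the set of block indices, with accuracy $\eta$ and failure probability $\varepsilon/2$. Let $\mathrm{Gen}(z)$ be the concatenation of the blocks sampled by $z$. Its seed length, arity and running time are as claimed.

**Decoding.** We first reduce to list recovery, as in [GI]. A *trial* for block $u$ picks $(y,i)$ at random, solves $S_i(x,y)=u$ for $x$, queries the oracle at $z=(x,y)$, and records the $i$-th part of the answer. If $u$ is uniform, then so is $(z,i)$.

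Let $\chi(z)$ be the probability that the oracle's whole answer at $z$ is correct. Let $\mathcal B$ be the set of blocks whose trial receives a wholly correct answer with probability less than $\varepsilon/4$, and let $\nu$ be its density. If $\nu\ge\eta$, then
$$\frac{\nu\varepsilon}{4}\ \ge\ \mathbb E_z\Big[\chi(z)\Pr_i[S_i(z)\in\mathcal B]\Big]\ \ge\ \frac\varepsilon2(\nu-\eta).$$
Thus $\nu\le2\eta$.

Run $\ell$ independent trials for each block, using the same coins for all blocks. This gives an $\ell$-listing with expected miss rate at most $3\eta$. On the non-dummy blocks, the expected miss rate is at most $6\eta$.

Lemma 9 now gives an $L$-listing of the third-stage blocks with expected error at most $15h\eta$. Apply the decoder of Lemma 8 three times. Each stage uses fresh coins, shared among its blocks. The expected distance from $f$ to the nearest final function is at most
$$8^3\cdot15h\eta+73\eta.$$
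This is at most $\delta/4$ when $c$ is small. By Markov's inequality, decoding succeeds with probability at least $3/4$.

There are five stages. Each is evaluated on demand, with overhead $\operatorname{poly}(n/(\varepsilon\delta))$. This proves (a). ∎

### 4.4 Proof of part (b)

Take $\mathrm{Gen}$ for success probability $\varepsilon^2/2$, and take the code $C$ of Fact C. Define
$$F(z,j)=C\big(f(\mathrm{Gen}(z))\big)_j .$$
The index $j$ has $O(\Lambda)$ bits.

Let $W$ have agreement at least $1/2+\varepsilon$ with $F$. Let $\kappa(z)$ be the correlation of $W(z,\cdot)$ with $F(z,\cdot)$. Since $\mathbb E\kappa\ge2\varepsilon$, we have $\mathbb E[\kappa\,1_{\kappa\ge\varepsilon}]\ge\varepsilon$.

Given $z$, list the codewords whose correlations $\kappa_1,\dots,\kappa_M$ with $W(z,\cdot)$ are at least $\varepsilon$. Their normalized Gram matrix has norm at most $1+M\varepsilon^2/2$. Hence
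$$M\varepsilon^2\le\sum_i\kappa_i^2\le1+M\varepsilon^2/2,$$
which implies $\sum_i\kappa_i^2\le2$.

Output the $i$-th message with probability $\kappa_i^2/2$, and an arbitrary message otherwise. This procedure computes $f(\mathrm{Gen}(z))$ with probability at least $\frac12\mathbb E[\kappa^21_{\kappa\ge\varepsilon}]\ge\varepsilon^2/2$. Now apply (a). ∎

## 5. Proofs of Theorem 2 and Corollary 3

Choose two code families from Fact D.

- $C_2$ has rate $R+\gamma/2$. It recovers from agreement $R+3\gamma/4$ with lists of size $\ell$, and outputs $\ell_2$ candidates.
- $C_1$ has rate $1-\gamma/4$. It recovers from a $\gamma/8$ fraction of errors with lists of size $\ell_2$, and outputs $\ell_1$ candidates.

By Gaussian elimination, we may assume that the message bits of $C_1$ appear among its code bits.

Let $q$ be the least power of two above $\log^3N$, and let $m$ be the largest integer with $q^{6m+1}\le N$. Use the graph of Section 3. Take permutations $\pi_1,\dots,\pi_d$ of $P$ from Fact A, for a small constant $\lambda$.

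**Encoding.** We redistribute symbols twice, in the manner of [AEL].

1. Split the message evenly among the vertices of $V$. Encode each part by $C_1$, cut the result into $D$ equal pieces, and put one piece on each incident edge.
2. At each $p\in P$, concatenate the incident pieces and encode them by $C_2$. Cut the result into $d$ equal segments, and send segment $j$ to $\pi_j(p)$.
3. The final symbol $(p',u)$ consists of the $u$-th symbols of the $d$ segments received by $p'$.

Pieces have between $\Omega(q)$ and $O(q^7)$ bits, so padding for divisibility costs $o(1)$ in rate. The rate is at least
$$(R+\gamma/2)(1-\gamma/4)-o(1)\ge R.$$
The alphabet has constant size, and each symbol is computed in polylogarithmic time.

**Decoding.** Let $\phi(p')$ be the fraction of positions $(p',u)$ whose list contains the true symbol, so that $\mathbb E\phi\ge R+\gamma$. The $C_2$-word of $p$ inherits lists with agreement at least $\mathbb E_j\phi(\pi_jp)$.

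By Fact A and Chebyshev's inequality, this agreement is at least $R+3\gamma/4$ for all but a $\nu=16\lambda^2/\gamma^2$ fraction of $p$. For those $p$, decoding $C_2$ gives $\ell_2$ candidates that include the truth.

These candidates supply lists for the $C_1$-words. By Markov's inequality, all but an $8\nu/\gamma$ fraction of $v$ obtain $\ell_1$ candidates that include the truth.

Let $\sigma(e,a,c)$ be 1 if candidate $a$ of $v(e)$ and candidate $c$ of $p(e)$ agree on the piece at $e$, and 0 otherwise. Let $b$ select the true candidate wherever it is listed. Then
$$\operatorname{opt}(b)\ge1-\nu-8\nu/\gamma.$$

Apply Theorem 5 with $k=\lceil\ell_1/\nu^2\rceil$, and read each message bit from the candidate selected at its vertex. There are $\ell_2^k=O(1)$ advice values, and $m/\sqrt q=o(1)$.

For the best advice, the expected fraction of edges on which the selected left candidate is wrong is at most
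$$(\nu+8\nu/\gamma)+\nu+\nu+o(1)\le12\nu/\gamma .$$
The two extra terms $\nu$ account for $Y$ and for the wrong labels of $b$.

The edges carry at most $2N$ bits in total. So the expected fraction of wrong message bits is at most $24\nu/\gamma$, which is at most $\delta/4$ for small $\lambda$. Markov's inequality gives success probability $3/4$. The decoder makes $O(q^{C'})$ queries for an absolute constant $C'$. This proves Theorem 2. ∎

**Proof of Corollary 3.** For each $\gamma>0$, [KMRS] give an infinite family of binary linear codes of rate $1-\gamma$ that are locally decodable from some constant fraction $\delta$ of errors. They use $\exp(O(\sqrt{\log N\log\log N}))$ queries.

Encode first by such a code and then by Theorem 2. Run the unique decoder on each circuit in the list. This multiplies the query complexity by $\operatorname{polylog}N$, and the same argument would apply to any better high-rate locally decodable code.

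Each nearby message appears in a constant-size list with probability at least $3/4$. So there are only $O(1)$ nearby messages, and $O(1)$ repetitions capture all of them.

For the binary statement, take $R=\gamma=\varepsilon/2$ and $\ell=O(\varepsilon^{-2})$. Concatenate with a constant-size binary linear code of rate $\Omega(\varepsilon^2)$ that has list size $\ell$ at agreement $1/2+\varepsilon/2$ [GHSZ], bundling outer symbols first if necessary. Overall agreement $1/2+\varepsilon$ forces at least an $\varepsilon$ fraction of the inner words to have agreement $1/2+\varepsilon/2$. Decoding the inner words therefore gives the lists that Theorem 2 needs. ∎

## 6. Proof of Theorem 4

Assume the hypothesis of the theorem. We first prove the following claim.

**Claim.** For every $f\in\mathrm{NP}$ and every $\delta=n^{-c}$, some probabilistic polynomial-time algorithm outputs a list of circuits that, with probability at least $3/4$, contains one that is $\delta$-close to $f$ on $\{0,1\}^n$.

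The outer formula and the hybrid argument follow O'Donnell [OD]. The new step replaces the non-uniform hard-core lemma by a slice function in the sense of Berkowitz [Ber].

Fix $\kappa>0$ with $\alpha<1/2-2\kappa$. Let $B$ be a large integer constant, and put $b=\lceil B\log n\rceil$. Take $\mathrm{Gen}$ from Theorem 1(a), with accuracy $\delta$ and success probability $n^{-11B}$. Let $k$ be its arity, and let $W$ be the power of two in $(k,2k]$. Throughout, $n$ is sufficiently large.

### 6.1 A gadget with an explicit hard core

A gadget input is a tuple $y=(z,w,s,e,u)$. Here $z$ is a seed, $0\le w<W$, $s$ is an affine function on $\mathbb F_2^k$, $e$ is a bit, and $0\le u<2^b$.

Put $Z=f(\mathrm{Gen}(z))$, and let $|Z|$ be its Hamming weight. For an integer $0\le\vartheta\le2^b$ define
$$g_\vartheta(y)=\begin{cases}1\big[\,|Z|>w,\ \text{ or }\ |Z|=w\text{ and }s(Z)=1\,\big]&\text{if }e=0,\\ 1[u<\vartheta]&\text{if }e=1.\end{cases}$$

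This is an NP predicate. When $e=0$, a certificate gives witnesses either for $w+1$ coordinates of $Z$, or for exactly $w$ coordinates whose indicator vector $Z'$ satisfies $s(Z')=1$. In the second case, either $|Z|>w$ or $Z'=Z$, so the certificate is sound.

Some $\vartheta$ satisfies $|\mathbb E g_\vartheta-1/2|\le2^{-b}$. Fix it for the analysis.

Let $\mathcal H$ be the event that $e=0$ and $w=|Z|$. It has probability $1/(2W)$ and does not depend on $s$. On $\mathcal H$, the gadget outputs the unbiased bit $s(Z)$. Let $\tilde g$ output a fresh random bit on $\mathcal H$ and agree with $g_\vartheta$ elsewhere.

### 6.2 The outer formula

Take an OR of $J=\lfloor2^b\ln2\rfloor$ ANDs. Each AND has $b$ inputs, and each input is a recursive majority-of-three of depth $d$. All $M=Jb3^d$ variables are distinct. Define $F$ and $\tilde F$ by substituting independent copies of $g_\vartheta$ and of $\tilde g$, respectively.

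We show that $\tilde F$ is nearly unpredictable from its inputs. Evaluate it twice on the same inputs, with independent fresh bits. The two values of one gadget are exchangeable, have mean $\mathbb Eg_\vartheta$, and differ with probability $1/(4W)$. Their joint law is therefore within $2^{-b}$, in total variation, of a pair of unbiased bits with correlation $1-1/(2W)$.

Majority-of-three sends the correlation $\rho\ge0$ of unbiased bits to $(3\rho+\rho^3)/4$. This multiplies $1-\rho$ by $1+(\rho+\rho^2)/4$. We can therefore choose $d=O(\kappa^{-1}\log W)$ so that the correlation falls to at most $\kappa$.

Both $3^d$ and the length of $y$ are at most $n^C$, for an integer $C\ge1$ that depends on $c$ and $\kappa$ but not on $B$. Indeed, $B$ affects them only through polylogarithmic factors. Take $B\ge4C$, so that $\Delta:=3^d2^{-b}\le2^{-3b/4}$.

Each recursive majority equals 1 with probability $1/2\pm\Delta$. It equals 1 in both evaluations with probability at most $(1+\kappa)/4+\Delta\le(1+2\kappa)/4$. For an AND, the corresponding probabilities are
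$$p_1=2^{-b}(1\pm O(b\Delta)),\qquad p_2\le4^{-b}(1+2\kappa)^b.$$

Let $\Gamma$ be the probability that $\tilde F=0$, conditioned on all gadget inputs. Then $\mathbb E\Gamma=(1-p_1)^J=1/2\pm O(b\Delta)$, and
$$\operatorname{Var}\Gamma=(1-2p_1+p_2)^J-(1-p_1)^{2J}\le Jp_2\le2^{-b}(1+2\kappa)^b.$$
So every predictor of $\tilde F$ has advantage at most
$$\mathbb E|\Gamma-1/2|\le2^{-b(1/2-2\kappa)}.\tag{2}$$

### 6.3 The language and its decoder

We encode $\vartheta$ in the input length. On inputs of length $N=n^{B+3C}+\vartheta$, the language reads $M$ gadget inputs from a prefix and evaluates $F$ with parameter $\vartheta$. The gadget inputs fit, and $N$ determines both $n$ and $\vartheta$. Inputs of all other lengths are rejected. The language is in NP because the formula is monotone and has polynomial size.

Let $\mathcal A$ be the algorithm assumed for this language. Choose $B$ large enough that $\alpha(B+3C)<B(1/2-2\kappa)$. By (2), the success probability of $\mathcal A$ against $F$ exceeds its success probability against $\tilde F$ by at least $N^{-\alpha}/2\ge n^{-B}$.

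Replace the gadgets by $\tilde g$ one at a time. For a uniform index $i$, the $i$-th replacement lowers the success probability by at least $n^{-B}/M\ge n^{-3B}=:\varepsilon_1$ on average.

Fix the coins of $\mathcal A$ and all other data, except for the affine function $s$ and the fresh bit of gadget $i$. Write $\mathcal A(s)$ for the resulting output. The two hybrids have equal success probability unless $y_i\in\mathcal H$ and the formula depends on its $i$-th variable. In that case their success probabilities are
$$\tfrac12\qquad\text{and}\qquad\tfrac12\pm\tfrac12\,\mathbb E_s(-1)^{\mathcal A(s)+s(Z)}.$$
Hence, with probability at least $\varepsilon_1$ over $i$ and the fixed data,
$$\big|\mathbb E_s(-1)^{\mathcal A(s)+s(Z)}\big|\ge\varepsilon_1 .$$
This expectation is the Fourier coefficient of $(-1)^{\mathcal A(\cdot)}$ at $(Z,1)$. Evaluating $\mathcal A(s)$ requires no values of $f$.

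Given a seed $z$, do the following.

1. Guess $\vartheta$ and $i$ uniformly.
2. Put $z$ in gadget $i$. Choose the coins of $\mathcal A$ and all remaining input bits, except $s$, at random.
3. Run the Goldreich–Levin algorithm [GL] on $\mathcal A(\cdot)$. In time $\operatorname{poly}(k/\varepsilon_1)$, it outputs $O(\varepsilon_1^{-2})$ characters. With probability at least $1/2$, they include every character whose coefficient has magnitude at least $\varepsilon_1$.
4. Output the first $k$ coordinates of a random character from this list.

For uniform $z$, this procedure outputs $f(\mathrm{Gen}(z))$ with probability $\Omega(\varepsilon_1^32^{-b})\ge n^{-11B}$. Theorem 1(a) now proves the Claim. Repetition raises the success probability in the Claim to $1-2^{-n}$.

### 6.4 Removing the list

This step is the search-to-decision argument of [BCGL], as used in [Tre]. Let $L\in\mathrm{NP}$ have witnesses of length $r=r(n)$, an increasing polynomial. Let $r'$ be the least power of two that is at least $r+2$.

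Define an NP language $f(x,H,i,j)$, where $H:\mathbb F_2^r\to\mathbb F_2^{r'}$ is affine and $i,j\in[r']$. It accepts if $i\le r$ and $x$ has a witness $w$ such that $w_i=1$ and the first $j$ bits of $H(w)$ are zero.

Apply the Claim to $f$, with accuracy $\delta\le n^{-c}/(32r'^2)$, and consider a good circuit in the list. By Markov's inequality and a union bound, the following holds for all but a $16r'^2\delta$ fraction of $x$: with probability at least $15/16$ over $H$, the circuit is correct on every pair $(i,j)$.

If $x\in L$, then with probability at least $1/8$ some $j$ isolates a unique witness [VV]. So, for each non-exceptional $x\in L$, the circuit's answers for some $j$ spell out a witness with probability at least $1/16$.

Try all listed circuits, all $j$, and $n$ independent choices of $H$. Accept only if a valid witness is found. The total error is at most $16r'^2\delta+2^{-\Omega(n)}\le n^{-c}$. This proves Theorem 4. ∎

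## References

- [AEL] N. Alon, J. Edmonds, M. Luby. Linear time erasure codes with nearly optimal recovery. FOCS 1995.
- [AKK] S. Arora, D. Karger, M. Karpinski. Polynomial time approximation schemes for dense instances of NP-hard problems. JCSS, 1999.
- [BCGL] S. Ben-David, B. Chor, O. Goldreich, M. Luby. On the theory of average case complexity. JCSS, 1992.
- [Ber] S. Berkowitz. On some relationships between monotone and non-monotone circuit complexity. Technical report, University of Toronto, 1982.
- [BKS] J. Buresh-Oppenheim, V. Kabanets, R. Santhanam. Uniform hardness amplification in NP via monotone codes. ECCC TR06-154.
- [DHIP] Y. Dikstein, M. Hopkins, R. Impagliazzo, T. Pitassi. High rate efficient local list decoding from HDX. arXiv:2601.22535.
- [GG] O. Gabber, Z. Galil. Explicit constructions of linear-sized superconcentrators. JCSS, 1981.
- [GHSZ] V. Guruswami, J. Håstad, M. Sudan, D. Zuckerman. Combinatorial bounds for list decoding. IEEE Trans. Inf. Theory, 2002.
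- [GI] V. Guruswami, P. Indyk. Expander-based constructions of efficiently decodable codes. FOCS 2001.
- [GL] O. Goldreich, L. Levin. A hard-core predicate for all one-way functions. STOC 1989.
- [GUV] V. Guruswami, C. Umans, S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh–Vardy codes. JACM, 2009.
- [HVV] A. Healy, S. Vadhan, E. Viola. Using nondeterminism to amplify hardness. SICOMP, 2006.
- [IJKW] R. Impagliazzo, R. Jaiswal, V. Kabanets, A. Wigderson. Uniform direct product theorems: simplified, optimized, and derandomized. SICOMP, 2010.
- [IW] R. Impagliazzo, A. Wigderson. P = BPP if E requires exponential circuits. STOC 1997.
- [KMRS] S. Kopparty, O. Meir, N. Ron-Zewi, S. Saraf. High-rate locally correctable and locally testable codes with sub-polynomial query complexity. JACM, 2017.
- [KO] T. Kaufman, I. Oppenheim. Construction of new local spectral high dimensional expanders. STOC 2018.
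- [KRSW] S. Kopparty, N. Ron-Zewi, S. Saraf, M. Wootters. Improved decoding of folded Reed–Solomon and multiplicity codes. FOCS 2018; arXiv:1805.01498.
- [OD] R. O'Donnell. Hardness amplification within NP. JCSS, 2004.
- [RVW] O. Reingold, S. Vadhan, A. Wigderson. Entropy waves, the zig-zag graph product, and new constant-degree expanders and extractors. FOCS 2000; ECCC TR01-018.
- [Sho] V. Shoup. New algorithms for finding irreducible polynomials over finite fields. Math. Comp., 1990.
- [STV] M. Sudan, L. Trevisan, S. Vadhan. Pseudorandom generators without the XOR lemma. JCSS, 2001.
- [Tre] L. Trevisan. On uniform amplification of hardness in NP. STOC 2005.
- [VV] L. Valiant, V. Vazirani. NP is as easy as detecting unique solutions. TCS, 1986.
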